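\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cX}{{\cal X}}
\newcommand{\one}{{\bf 1}}
\newcommand{\eps}{\epsilon}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\ep}{\hfill{\vrule height 10pt width 8pt depth 0pt}\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\begin{document}
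\title{The Spectral Diagram of Random Quantum Walks on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\begin{abstract}
We study, for all coin matrices $C\in U(q)$, the random quantum walks on homogeneous trees of degree $q\geq 3$ introduced by Hamza and Joye. For any law of the random phases with a square integrable density, we prove that singular continuous spectrum is almost surely absent. We separate pure point from absolutely continuous spectrum by a necessary and sufficient criterion which covers the critical case. For uniform phases the criterion involves only the spectral radius $\lambda(C)$ of an explicit $2q\times 2q$ matrix: an irreducible coin yields pure point spectrum if $\lambda(C)\leq 1$ and purely absolutely continuous spectrum if $\lambda(C)>1$. Reducible coins are classified as well. The method also excludes singular continuous spectrum for the Anderson model on the Bethe lattice.
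\end{abstract}

\section{Introduction}

A quantum walk is a unitary operator which moves a particle with an internal state between neighboring vertices of a graph. Once dressed with static random phases, it is a discrete time counterpart of the Anderson Hamiltonian, and one asks for the nature of its spectrum. Hamza and Joye \cite{HJ} defined such walks $U_\omega(C)$ on the homogeneous tree of degree $q\geq 3$, with a coin matrix $C\in U(q)$ as parameter. They proved that the spectrum is almost surely pure point for $C$ near certain permutation matrices, and purely absolutely continuous near certain others. For $q=3,4$ they also determined the spectral type along special families of coins joining these two regions. Walks on trees without disorder were later analyzed in \cite{JM,T}, and Joye, Schaefer and Warzel \cite{JSW} proved dynamical localization at large disorder for scattering walks on general graphs of bounded degree. To our knowledge, the spectral type of $U_\omega(C)$ for a general coin has remained open.

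For the Anderson model on the Bethe lattice, Abou-Chacra, Anderson and Thouless \cite{AAT} predicted the location of the transition from the stability of a real solution of the recursion for the Green function. Absolutely continuous spectrum at weak disorder is due to Klein \cite{Kl}. Aizenman and Warzel \cite{AW} proved, for a class of unbounded potentials, a criterion for absolutely continuous spectrum which complements the fractional moment criterion for localization except where a certain free energy takes its critical value. Their work leaves open whether this exceptional set carries singular continuous spectrum. Aggarwal and Lopatto \cite{AL} established sharp mobility edges at large degree. In the physics literature, Chalker and Siak \cite{CS} observed that phase randomization makes a related model on the tree solvable.

In this paper we treat all $q\geq 3$ and all $C\in U(q)$, for a class of phase distributions containing that of \cite{HJ}. First, we show that $U_\omega(C)$ has almost surely no singular continuous spectrum, see Theorem \ref{nosc}. Second, we prove that a criterion of the type proposed in \cite{AAT} is both necessary and sufficient for localization, and that critical quasi-energies are localized, see Theorem \ref{crit}. Third, for uniform phases we obtain the whole spectral diagram in closed form, see Theorem \ref{haar}. In particular, there is an explicit continuous function $\lambda$ on $U(q)$ such that for every irreducible coin, for instance every coin without zero entries, almost surely
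\[
\begin{array}{ll}
U_\omega(C)\ \mbox{is pure point} & \mbox{if }\lambda(C)\leq 1,\\[2pt]
U_\omega(C)\ \mbox{is purely absolutely continuous} & \mbox{if }\lambda(C)>1 .
\end{array}
\]
In the first case we also compute the averaged eigenfunction correlator exactly. For other phase distributions the criterion depends on the quasi-energy and involves a fixed point equation which we do not solve. Corollary \ref{general} then gives explicit sufficient conditions on both sides, which meet as the distribution becomes uniform.

The main step is to view the squared modulus of a generalized eigenfunction as a Radon--Nikodym cocycle, and to prove its summability by a version of the trifurcation argument of Burton and Keane \cite{BK}, combined with mass transport \cite{BLPS}. The relation between such cocycles and the ends of a tree is studied in an abstract setting by Tserunyan and Tucker-Drob \cite{TT}. We also use spectral averaging in the manner of Simon and Wolff \cite{SW}, a comparison of quantiles inspired by \cite{ASW,AW}, the operator method of Kunz and Souillard \cite{KuS}, and arguments familiar from branching random walks \cite{DL,LP}.

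The next section describes the model and the tools. Singular continuous spectrum is excluded in Section \ref{secsc}, the criterion is proved in Section \ref{seccrit}, and Section \ref{secdiag} contains the spectral diagrams. Appendix \ref{appA} proves a technical lemma, and Appendix \ref{appB} applies the method to the Anderson model.

\section{General Setup}

Let $A_q=\{a_1,\dots,a_q\}$, with indices taken modulo $q$. The tree $\cT_q$ is the Cayley graph of the group generated by $A_q$, with relations $a_{j+q/2}=a_j^{-1}$ for $q$ even and $a_j^2=1$ for $q$ odd. The walk of \cite{HJ} is the operator $U=U_\omega(C)={\mathbb D}_\omega W$ on $l^2(\cT_q)\otimes\C^q$, where
\[
W\,x\otimes a_k=\sum_j C_{jk}\; xa_{j+s(x)}\otimes a_j .
\]
Here $s(x)=0$ for $q$ even. For $q$ odd, $s(x)$ equals $1$ or $2$ according as the length $|x|$ is even or odd. The operator ${\mathbb D}_\omega$ multiplies the basis vectors by i.i.d.\ phases $\e^{i\omega}$. We assume throughout that their law has a density $l\in L^2(\T)$. Densities and integrals on the torus $\T$, on the unit circle $\U$ and on their powers refer to normalized Haar measure.

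We identify $xa_{j+s(x)}\otimes a_j$ with the vector $\delta_e$ of the directed edge $e=(x,xa_{j+s(x)})$. Then
\[
W\delta_{(x,y)}=\sum_{y'\sim y}S^y_{y'x}\,\delta_{(y,y')},\qquad {\mathbb D}_\omega\delta_e=\e^{i\omega_e}\delta_e .
\]
If the neighbor $ya_j$ is labeled by $j$, the unitary scattering matrices $S^y$ are given by $S^y_{j,k+q/2}=C_{jk}$ for $q$ even. For $q$ odd, $S^y_{j+1,k+2}=C_{jk}$ if $|y|$ is even and $S^y_{j+2,k+1}=C_{jk}$ if $|y|$ is odd. They are invariant under the group $\Gamma$ of left translations by words of even length, which acts freely and has $2q$ orbits of directed edges.

Let $\bar e$ be the reverse of $e$ and put $\phi_e=\phi_{\bar e}=\omega_e+\omega_{\bar e}$. These variables are i.i.d.\ over undirected edges, with the continuous density $\rho=l*l$. We write $\rho_-=\min\rho$ and $\rho_+=\max\rho$.

Decompose each $S^y$ into irreducible diagonal blocks, and split $y$ into one vertex for each block. The tree falls apart into subtrees, which we call {\em clusters}, and $U$ is the direct sum of its restrictions to them. We call $C$ {\em irreducible} if all $S^y$ are, so that $\cT_q$ is the only cluster. Unless stated otherwise we work in a fixed cluster $T$, and $\Gamma$ denotes its stabilizer. The quotient $T/\Gamma$ is a finite connected multigraph. We call $T$ {\em finite}, {\em linear} or {\em branching} according as the quotient has zero, one, or at least two independent cycles.

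The {\em children} of $e=(x,y)$ are the edges $(y,y')$ of $T$ with $y'\neq x$. The {\em branch} of $e$ is the component of $y$ once $e$ is removed. A {\em path} of length $n$ is a sequence $\pi=(e_0,\dots,e_n)$ in which each edge is a child of the preceding one. Its reverse is $\bar\pi=(\bar e_n,\dots,\bar e_0)$, and $e_n$ is a {\em descendant} of $e_0$ if $n\geq1$. An edge $e$ is a {\em core} edge if the branches of $e$ and $\bar e$ are both infinite. In an infinite cluster the other edges form finite trees of bounded size attached to the core.

The core of a linear cluster is a line. The core of a branching cluster covers a finite connected multigraph of minimal degree at least two which is not a cycle. The non-backtracking walk on such a graph is irreducible \cite{KoS}, so in the branching case:
\begin{itemize}
\item[(G)] every core edge has descendants in every orbit of core edges, and has a descendant with two core children.
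\end{itemize}

\subsection{Scattering at a Vertex}

Let $S$ be the scattering matrix at the head of $e$, indexed by $e$ and its children $b$, and let $S'$ be its submatrix on the children. Given numbers $|g_b|\leq1$, put $G={\rm diag}(g_b)$ and
\be\label{deft}
t_e(b)=\big[(1-S'G)^{-1}S_{\cdot e}\big]_b,\qquad F_e(g)=S_{ee}+\sum_b S_{eb}\,g_b\,t_e(b).
\ee
These are the transmission and reflection amplitudes when each child $b$ returns $g_b$ times what it receives. Where $1-S'G$ is singular we set $F_e=1$.

\begin{lem}\label{vertex}
i) The matrix $1-S'G$ is invertible if all $|g_b|<1$, and for almost all unimodular $(g_b)$. Whenever it is invertible,
\be\label{flux}
1-|F_e|^2=\sum_b|t_e(b)|^2(1-|g_b|^2).
\ee
ii) For almost all unimodular $(g_b)$, no $t_e(b)$ vanishes.\\
iii) Fix a child $b$. For almost all unimodular values attached to the other children, $F_e=\Psi(g_b)$ for an automorphism $\Psi$ of the disc. Moreover, for $g_b,g_{\bar e}\in\U$,
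\[
|\Psi'(g_b)|=|t_e(b)|^2,\qquad\mbox{and}\qquad g_{\bar e}F_e=1\iff g_bF_{\bar b}=1 .
\]
\end{lem}
\pf The determinant of $1-S'G$ is a polynomial equal to $1$ at the origin, and a nonzero polynomial vanishes only on a null subset of the torus. The unitary $S$ maps $(1,(g_bt_e(b))_b)$ to $(F_e,(t_e(b))_b)$, which gives (\ref{flux}).

By irreducibility there is a shortest sequence $e,c_1,\dots,c_k,b$ with $S_{bc_k}\cdots S_{c_1e}\neq0$. By minimality, this product is the coefficient of $g_{c_1}\cdots g_{c_k}$ in the Taylor series of $t_e(b)$. This proves ii).

Eliminating the other children leaves a unitary matrix $\big(\begin{smallmatrix}\alpha&\tau'\\ \tau&\alpha'\end{smallmatrix}\big)$, rational in their $g$'s, with
\be\label{two}
t_e(b)=\frac{\tau}{1-\alpha'g_b},\qquad F_e=\alpha+\frac{\tau\tau'g_b}{1-\alpha'g_b},\qquad F_{\bar b}=\alpha'+\frac{\tau\tau'g_{\bar e}}{1-\alpha g_{\bar e}} .
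\ee
Here $|\tau'|=|\tau|\neq0$ by ii). Both equations in iii) read $(1-\alpha g_{\bar e})(1-\alpha'g_b)=\tau\tau'g_{\bar e}g_b$. \ep

Formula (\ref{deft}) also makes sense before the vertices are split, with $q-1$ children. It then gives $t_e(b)=0$ if $e$ and $b$ lie in different clusters, and the previous value otherwise. We define a matrix $M(C)$, indexed by the $2q$ orbits of directed edges of $\cT_q$, by
\be\label{defM}
M_{eb}=\int_{\U^{q-1}}\Big|\big[(1-S'G)^{-1}S_{\cdot e}\big]_b\Big|\,dg\quad\mbox{if $b$ is a child of $e$},
\ee
the other entries being zero. Let $\lambda(C)$ be its spectral radius, and $\lambda_T$ the spectral radius of the block belonging to $T$.

By Lemma \ref{vertex} iii), $\int|t_e(b)|^2dg\leq 1$. Together with almost everywhere convergence, this shows that $|t_e(b)|\in L^1(\U^{q-1})$ depends continuously on $C$. Hence so does $\lambda(C)$.

\subsection{Spectral Criteria}

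Let $P_e$ project on the span of the $\delta_b$ and $\delta_{\bar b}$, with $b$ a descendant of $e$. For $|z|<1$ set
\[
\psi=(1-zP_eU)^{-1}\delta_e,\qquad f_e(z)=(W\psi)(\bar e),\qquad g_e(z)=z^2\e^{i\phi_e}f_e(z).
\]
The identity $\|W\psi\|=\|\psi\|$ reads $1-|f_e|^2=(1-|z|^2)\|P_eW\psi\|^2$, so $|f_e|\leq1$. Beyond a child $b$, the vector $\psi$ is $\psi(b)$ times the corresponding vector for $b$. Therefore
\be\label{rec}
f_e=F_e\big((g_b)_b\big),\qquad \psi(b)=z\e^{i\omega_b}t_e(b)\psi(e),\qquad \psi(\bar b)=z\e^{i\omega_{\bar b}}f_b\,\psi(b).
\ee
This recursion determines the Taylor coefficients of $f_e$, so $f_e$ depends only on the $\phi_b$ with $b$ a descendant of $e$. The same reasoning on both sides of $e$ gives
\be\label{green}
\bra\delta_e|(1-zU)^{-1}\delta_e\ket=\frac1{1-g_e(z)f_{\bar e}(z)} .
\ee

Let $\mu_e$ be the spectral measure of $\delta_e$ on $\T$. Boundary values at $\theta\in\T$ are limits along $z=r\e^{-i\theta}$, $r\uparrow1$. By (\ref{green}) and the standard theory of Carath\'eodory functions \cite[Section 1.3]{Si}:
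\begin{itemize}
\item the absolutely continuous part of $\mu_e$ has density $(1-|g_ef_{\bar e}|^2)/|1-g_ef_{\bar e}|^2$;
\item the singular part $\mu_e^{s}$ is carried by the $\theta$ at which $g_ef_{\bar e}\to1$;
\item the average of $\mu_e$ over a uniformly distributed $\phi_e$ is Lebesgue measure.
\end{itemize}
In particular $\E\mu_e$ has a density $n(\theta)\leq\rho_+$. Call $\theta$ {\em regular} if all $f_e$ have boundary values at $\theta$ almost surely. Almost every $\theta$ is regular, by the theorems of Fatou and Fubini.

\begin{lem}\label{01}
At a regular $\theta$, either $|f_e|=1$ for all $e$ in $T$ almost surely, or $|f_ef_{\bar e}|<1$ for all $e$ in $T$ almost surely.
\end{lem}
\pf Given the $f_b$, the determinant of $1-S'G$ is a nonzero polynomial in the $\e^{i\phi_b}$. So (\ref{flux}) holds almost surely for the boundary values, and $|f_e|=1$ if $|f_b|=1$ for all children.

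Conversely, suppose $|f_e|=1$ and let $I$ be the set of children with $|f_b|<1$. By (\ref{flux}), $t_e$ vanishes on $I$. Hence $t_e$ still solves its linear system after $f_b$ is replaced by $1$ for $b\in I$. The modified $(g_b)$ have an absolutely continuous law on the torus, so $I$ is almost surely empty by Lemma \ref{vertex} ii).

Up to null sets, the event $|f_ef_{\bar e}|=1$ is thus independent of $e$, and it does not involve the phases in any given ball. Kolmogorov's zero-one law concludes. \ep

We denote by $\Sigma_T$ the deterministic set of regular $\theta$ at which the second alternative holds.

\subsection{Reflecting Solutions}

Fix $\theta$. A {\em reflecting solution} at $\theta$ is a $\Gamma$-invariant family $(p_e)$ of probability densities on $\U$ with the following property: if the $g_b$ are independent with densities $p_b$, and $\phi_e$ is independent of them with density $\rho$, then
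\be\label{rde}
g_e=\e^{i(\phi_e-2\theta)}f_e,\qquad f_e=F_e\big((g_b)_b\big),
\ee
has density $p_e$. This is the analogue of the real solution of \cite{AAT}. Each $p_e$ is an average of translates of $\rho$, so it is continuous with values in $[\rho_-,\rho_+]$. Solutions exist by the Schauder--Tychonoff theorem, applied to the weak-$*$ compact set of invariant families of densities bounded by $\rho_+$. At a regular $\theta\notin\Sigma_T$ the boundary values provide a solution, which we call {\em physical}.

By Kolmogorov's extension theorem, a solution defines a $\Gamma$-invariant law $\P$ for a configuration $(\phi_e,f_e)_e$ obeying (\ref{rde}) on every edge. On a finite subtree, one samples the phases and the outward $f_b$ of the terminal edges independently, and computes the rest. Let $\cB_e$ be generated by $f_e$ and by the $(\phi_b,f_b)$ of the descendants of $e$. Then $\cB_e$, $\cB_{\bar e}$ and $\phi_e$ are independent and determine the configuration. The $\cB_e$ of edges with disjoint branches are independent as well.

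For a path $\pi=(e_0,\dots,e_n)$ put
\be\label{defw}
w(\pi)=\prod_{k=0}^{n-1}|t_{e_k}(e_{k+1})|^2,\qquad \Lambda=\limsup_{n\to\infty}\Big(\sum_{|\pi|=n}\E\sqrt{w(\pi)}\Big)^{1/n},
\ee
where the sum runs over paths modulo $\Gamma$. By Lemma \ref{vertex},
\be\label{mob}
f_{e_0}=\Phi_\pi(g_{e_n}),\qquad w(\pi)=|\Phi_\pi'(g_{e_n})| ,
\ee
for a $\cB_{\bar e_n}$-measurable automorphism $\Phi_\pi$ of the disc. Consequently $\E w(\pi)\leq\rho_+$. Also, given $g_{e_n}$, the weight $w(\pi)$ is independent of $\cB_{e_n}$. We let $Z_e$ be the sum of $w(\pi)$ over all paths from $e$, including the path of length $0$.

We next condition on $\e^{i\theta}$ being a generalized eigenvalue. Keep $\cB_e$ and $\cB_{\bar e}$, and replace $\phi_e$ by the value $\phi_e^*$ for which $g_ef_{\bar e}=1$. Let $\Q_e=\Q_{\bar e}$ be the image of $\rho(\phi_e^*)\,\P$ under this map. It is a measure of mass at most $\rho_+$, the family $(\Q_e)$ is $\Gamma$-equivariant, and
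\be\label{QP}
\Q_e=p_{\bar e}(1/f_e)\,\P\qquad\mbox{on }\cB_e .
\ee

\begin{lem}\label{base}
For any path $\pi$ from $e$ to $b$, $\Q_b=w(\pi)\,\Q_e$. In particular the measures $\Q_e$ are mutually equivalent, and $w(\bar\pi)=1/w(\pi)$ almost everywhere for them.
\end{lem}
\pf It suffices to treat a child $b$ of $e$. Fix $\cB_{\bar e}$, $\cB_b$, and the pairs $(\phi_c,\cB_c)$ of the other children $c$. Only $(\phi_e,\phi_b)$ remain. By Lemma \ref{vertex} iii), both measures live on the curve $g_{\bar e}\Psi(g_b)=1$. On it, $\Q_e$ is $\rho(\phi_e)\rho(\phi_b)\,d\phi_b$ and $\Q_b$ is $\rho(\phi_e)\rho(\phi_b)\,d\phi_e$. Finally $|d\phi_e/d\phi_b|=|\Psi'(g_b)|=|t_e(b)|^2>0$. \ep

We call a solution {\em resonant} if $\Q_e\neq0$, which is automatic if $\rho_->0$. We call it {\em summable} if
\be\label{summ}
\sum_b\frac{d\Q_b}{d\Q_e}<\infty\qquad\Q_e\mbox{-almost everywhere},
\ee
the sum being over all directed edges of $T$. This does not depend on $e$.

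\begin{lem}\label{link}
i) If some reflecting solution at $\theta$ has $Z_e+Z_{\bar e}<\infty$ $\P$-almost surely for some $e$, then $\theta\notin\Sigma_T$.\\
ii) With $\Q_e^\theta$ built from the physical solution,
\be\label{disint}
\P(d\phi)\,\mu_e^s(d\theta)=\one_{\theta\notin\Sigma_T}\,\Q_e^\theta(d\phi)\,d\theta .
\ee
\end{lem}
\pf i) Take a configuration with $Z_e<\infty$ and any $\omega$ compatible with $\phi$. Put $A=\e^{-i\theta}P_eU$. Starting from $\psi(e)=1$, define $\psi$ on the branch of $e$ by (\ref{rec}), with $z=\e^{-i\theta}$ and the $f_b$ of the configuration. Then $\|\psi\|^2\leq2Z_e$, $(1-A)\psi=\delta_e$ and $(W\psi)(\bar e)=f_e$. By the mean ergodic theorem for the contraction $A$,
\[
(1-rA)^{-1}\delta_e=\psi-(1-r)(1-rA)^{-1}A\psi\longrightarrow\psi-v,\qquad\mbox{with }Av=v .
\]
Since $\|P_eUv\|=\|v\|$, we have $(Wv)(\bar e)=0$. Hence $f_e(r\e^{-i\theta})$ tends to the unimodular number $f_e$. The same holds for $\bar e$.

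ii) Fix all phases except $\phi_e$, and let $B$ be the set of $\theta$ at which $f_ef_{\bar e}$ has a unimodular boundary value. Then $\mu_e^s$ is the restriction of $\mu_e$ to $B$. So the measure $d\phi_e\,\mu_e^s(d\theta)$ has $\theta$-marginal $\one_B\,d\theta$, and it is carried by the graph $\phi_e=\phi_e^*(\theta)$. Multiply by $\rho(\phi_e)$, integrate over the other phases and use Lemma \ref{01}. \ep

\section{Absence of Singular Continuous Spectrum}\label{secsc}

\begin{thm}\label{nosc}
Let $q\geq3$, $C\in U(q)$ and $l\in L^2(\T)$. Almost surely, for every cluster $T$ and every edge $e$ of $T$, the measure $\mu_e$ is equivalent to Lebesgue measure on $\Sigma_T$ and is pure point on $\T\setminus\Sigma_T$. In particular $U_\omega(C)$ has no singular continuous spectrum.
\end{thm}

The task is to show that the physical solution is summable. We treat linear and branching clusters separately.

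\subsection{Linear Clusters}

For consecutive core edges, $M_{eb}$ is the average of $|\Psi'|^{1/2}$. Since $\int|\Psi'|=1$, we have $M_{eb}\leq1$, with equality if and only if $\alpha$ and $\alpha'$ in (\ref{two}) vanish identically. On a linear cluster $\lambda_T$ is the geometric mean of these entries over a period, so $\lambda_T\leq 1$.

\begin{prop}\label{line}
Let $T$ be linear. If $\lambda_T=1$, then $\Sigma_T$ has full measure. If $\lambda_T<1$, every reflecting solution has $\Lambda<1$, and $\Sigma_T$ is empty.
\end{prop}
\pf If $\lambda_T=1$, the rational functions $\alpha,\alpha'$ vanish at each core vertex. Then $|f_e(z)|\leq|z|^2|f_b(z)|$ for consecutive core edges, so $f_e=0$ on the core.

Let $\lambda_T<1$. For a path $\pi$, let $\Psi_k$ be the automorphism attached to $(e_k,e_{k+1})$. The $\Psi_k$ and the phases along $\pi$ are independent. Define contractions on $L^2(\U)$ by
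\[
V_kh=\E\big[|\Psi_k'|^{1/2}\,h\circ\Psi_k\big],\qquad (Rh)(\zeta)=\E\,h(\e^{i(\phi-2\theta)}\zeta).
\]
By (\ref{mob}), $\E\sqrt{w(\pi)}\leq\rho_+\|V_{n-1}R\cdots RV_0\|$. The operator $R$ is compact, and it preserves the norm of constant functions only. So $\|RV_kR\|=1$ would force $V_k1$ to be a constant of modulus one. This is impossible if $\Psi_k$ is not almost surely a rotation, because then $\int V_k1<1$. Such a step occurs in every period of the core, so $\E\sqrt{w(\pi)}$ decays exponentially.

The number of paths of length $n$ modulo $\Gamma$ is bounded, hence $\Lambda<1$. Thus all $Z_e$ are almost surely finite, and Lemma \ref{link} i) applies. \ep

\subsection{Branching Clusters}

We state the key step in a form that can be reused in Appendix \ref{appB}. Let $\Gamma$ act on a probability space and preserve $\P$. Suppose we are given the following $\Gamma$-equivariant families, indexed by the directed edges of $T$:
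\begin{itemize}
\item $\sigma$-algebras $\cB_e$, decreasing along paths and independent for disjoint branches;
\item $\cB_e$-measurable variables $Y_e^k>0$, $v_e^k(b)\geq0$ and $v_e(b)>0$, for $k\in{\mathbb N}$ and $b$ a child of $e$;
\item mutually equivalent finite measures $\Q_e$.
\end{itemize}

\begin{prop}\label{BK}
Let $T$ be branching, and assume that\\
a) $Y_e^k\geq\sum_bv_e^k(b)Y_b^k$ and $v_e^k(b)\to v_e(b)$ as $k\to\infty$, $\P$-almost surely;\\
b) $\Q_e\ll\P$ on $\cB_e$, and $\Q_b=v_e(b)\Q_e$ for each child $b$ of $e$.\\
Then (\ref{summ}) holds.
\end{prop}
\pf {\em Step 1: the $Y^k_b$ have a common scale.} Fix a core edge $e$. Let $D_k$ be the distribution function of $Y_e^k$, and $\xi_k$ a median. By (G), $e$ has two descendants in its own orbit with disjoint branches. By a), $Y^k_e$ dominates each of the two corresponding independent copies of itself, up to a factor which converges to a positive limit. So for each $\eps>0$ there is $K>1$ such that, for large $k$,
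\[
D_k(x)\leq D_k(Kx)^2+\eps\qquad\mbox{for all }x>0 .
\]
For $j\geq1$, the numbers $x_j=D_k(K^{-j}\xi_k)$ and $y_j=1-D_k(K^j\xi_k)$ are at most $1/2$. The inequality therefore gives
\[
x_{j+1}\leq\tfrac12x_j+\eps,\qquad y_{j+1}\leq\tfrac23(y_j+\eps).
\]
Hence $\log(Y_e^k/\xi_k)$ is tight under $\P$. Any core edge $b$ has both an ancestor and a descendant in the orbit of $e$, so $\log(Y_b^k/\xi_k)$ is tight too. By b), it is also tight under each of the measures $\Q$.

{\em Step 2: balanced vertices.} Put $m^k(b)=Y_b^k\,d\Q_b/d\Q_e$. Consider a vertex $x$ with at least three outgoing core edges. Let $m^k_x$ be the maximum of $m^k$ on these edges, and call $x$ {\em balanced} if $m^k\geq\delta m^k_x$ on all of them. This event $A_x^{k}$ does not depend on the base edge $e$, so it is $\Gamma$-equivariant. By Step 1,
\be\label{bal}
\lim_{\delta\to0}\ \limsup_{k\to\infty}\ \Q_e\big((A_x^{k})^c\big)=0 .
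\ee

{\em Step 3: there are few balanced vertices.} Let $V$ be a finite set of translates of $x$. We claim that $\Q_e$-almost everywhere, for all large $k$, at most $N_\delta=1+2q/\delta$ vertices of $V$ are balanced.

By a) and b), for any edge $b$ and any fixed finite family of descendants $b'$ with disjoint branches, we have for large $k$
\be\label{superflow}
m^k(b)\geq\frac12\sum_{b'}m^k(b') .
\ee
We use this for the finitely many families made of edges leaving $V$. Suppose that $N$ vertices of $V$ are balanced, and let $x_0$ minimize $m^k_x$ among them. Each of the other $N-1$ has at least two outgoing core edges pointing away from $x_0$. On each of these edges $m^k\geq\delta m^k_{x_0}$.

At most $N-1$ of these edges have a balanced vertex of $V$ in their branch, since such an edge is determined by a nearest one. The remaining ones number at least $N-1$ and have disjoint branches. They descend from the at most $q$ core edges leaving $x_0$. So (\ref{superflow}) gives $(N-1)\delta m^k_{x_0}\leq2q\,m^k_{x_0}$, which proves the claim.

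{\em Step 4: mass transport.} Fix an edge $b$ and a finite set $\Gamma_0\subset\Gamma$, and put $X=\sum_{\gamma\in\Gamma_0}d\Q_{\gamma b}/d\Q_e$. By equivariance,
\[
\int_{A_x^k}X\,d\Q_e=\sum_{\gamma\in\Gamma_0}\Q_{\gamma b}(A_x^k)=\int\#\{\gamma\in\Gamma_0:\gamma^{-1}x\mbox{ is balanced}\}\,d\Q_b .
\]
By Step 3 and Fatou's lemma, the upper limit of the right side as $k\to\infty$ is at most $N_\delta\|\Q_b\|$, where $\|\Q_b\|$ is the total mass. Thus for every $L>0$,
\[
\Q_e(X>L)\leq\frac{N_\delta\|\Q_b\|}{L}+\limsup_{k\to\infty}\Q_e\big((A_x^k)^c\big).
\]
Let $\Gamma_0\uparrow\Gamma$, then $L\to\infty$, then $\delta\to0$. By (\ref{bal}), the sum over the orbit of $b$ is finite almost everywhere. There are finitely many orbits. \ep

\noindent{\bf Proof of Theorem \ref{nosc}:} By Lemma \ref{01}, the absolutely continuous part of $\mu_e$ has a density which is positive almost everywhere on $\Sigma_T$ and zero almost everywhere outside. By (\ref{disint}), $\mu_e^s(\Sigma_T)=0$ almost surely. It remains to show that $\mu_e^s$ is pure point.

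For almost every $\theta\notin\Sigma_T$ the physical solution is summable. This is trivial for finite clusters, and follows from Proposition \ref{line} and (\ref{QP}) for linear ones. For branching clusters take $z_k=(1-1/k)\e^{-i\theta}$ and
\[
Y_e^k=1-|g_e(z_k)|^2,\qquad v_e^k(b)=|t_e(b)|^2\mbox{ evaluated at }z_k .
\]
Hypothesis a) of Proposition \ref{BK} follows from (\ref{flux}), and b) from (\ref{QP}) and Lemma \ref{base}.

Now consider the vector
\be\label{uz}
u_z=(1-g_ef_{\bar e})\,(1-zU)^{-1}\delta_e ,
\ee
which has $u_z(e)=1$ by (\ref{green}). Its other entries are given by (\ref{rec}) on both sides of $e$. Hence, for $\Q_e^\theta$-almost every $\phi$, it converges pointwise as $r\uparrow1$ to a vector $u$ with $|u(b)|^2=d\Q_b/d\Q_e$. Since $g_ef_{\bar e}\to1$, we have $Uu=\e^{i\theta}u$, and $u\in l^2$ by summability. By (\ref{disint}), $\mu_e^s$ is almost surely carried by the countable set of eigenvalues of $U$. \ep

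\section{The Localization Criterion}\label{seccrit}

Finite clusters are pure point, and linear ones are settled by Proposition \ref{line}. The set where $n(\theta)=0$ almost surely has $\mu_e$-measure zero. The next theorem therefore completes the identification of the spectral type.

\begin{thm}\label{crit}
Let $T$ be a branching cluster. A resonant reflecting solution is summable if and only if $\Lambda\leq1$. Moreover, for almost every $\theta$ with $n(\theta)>0$,
\[
\theta\notin\Sigma_T\iff\mbox{some resonant reflecting solution at $\theta$ has }\Lambda\leq1 .
\]
\end{thm}

Since $\rho$ may vanish on an arc, we need the following mixing properties. They are proved in Appendix \ref{appA}.

\begin{lem}\label{mix}
Consider a resonant solution on a branching cluster which is summable or has $\Lambda\leq1$. There are $c\in(0,1)$ and $N<\infty$ with the following properties.\\
i) For core edges $e$ we have $p_e\geq c$. Consequently $c\,\P\leq\Q_e\leq\rho_+\P$ on $\cB_e$, and $\E[H|g_e]\leq(\rho_+/c)\E H$ for $\cB_e$-measurable $H\geq0$.\\
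ii) For every $K$ there is a core path $\pi$ with $\P(w(\pi)\geq K)>0$.\\
iii) For any core edges $e,e'$ there is a core path $\chi$ of length at most $N$, from $e$ to some $b\in\Gamma e'$, such that for all $\cB_b$-measurable $H\geq0$,
\[
\E\big[\one_{w(\chi)\geq c}\,H\,\big|\,g_e\big]\geq c\,\E H .
\]
\end{lem}

We call $\chi$ a {\em connector}. Below, paths are core paths unless stated otherwise.

\subsection{Summability Implies $\Lambda\leq1$}

Fix a core edge $e$. By Lemma \ref{mix} i), $Z_e<\infty$ $\P$-almost surely. So $h(s)=\E(1-\e^{-sZ_e})$ is positive and tends to $0$ as $s\downarrow0$.

Extend each path $\pi$ of length $n$ from $e$ by a connector $\chi_\pi$ ending at an edge $b_\pi\in\Gamma e$. The $b_\pi$ have disjoint branches, and
\[
Z_e\geq\sum_\pi v_\pi Z_{b_\pi},\qquad v_\pi=c\,\min(1,w(\pi))\,\one_{w(\chi_\pi)\geq c}\in[0,1].
\]
By concavity, $x_\pi=1-\exp(-sv_\pi Z_{b_\pi})$ lies between $v_\pi(1-\e^{-sZ_{b_\pi}})$ and $1-\e^{-sZ_{b_\pi}}$. The $Z_{b_\pi}$ are independent copies of $Z_e$. By inclusion-exclusion and Lemma \ref{mix} iii),
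\[
h(s)\geq\sum_\pi\E x_\pi-\sum_{\pi\neq\pi'}\E x_\pi x_{\pi'}\geq c^2h(s)\sum_\pi\E\min(1,w(\pi))-q^{2n}h(s)^2 .
\]
Dividing by $h(s)$ and letting $s\downarrow 0$, we get for every $n$
\be\label{firstmom}
\sum_{\pi\ {\rm from}\ e,\ |\pi|=n}\E\min(1,w(\pi))\leq c^{-2}.
\ee

We now use the reversal of paths, which is the source of the exponent $1/2$ in (\ref{defw}). By Lemmas \ref{base} and \ref{mix} i), for any path $\pi'$ and any $x>0$,
\be\label{rev}
\rho_+\,\E\min\big(1,x\,w(\bar\pi')\big)\geq c\,\E\big[w(\pi')\min(1,x/w(\pi'))\big]=c\,\E\min\big(x,w(\pi')\big).
\ee
Given paths $\pi,\pi'$ of length $n$ modulo $\Gamma$, join $\pi$ to a translate of $\bar\pi'$ by a connector $\chi$. Distinct pairs give distinct paths modulo $\Gamma$, of lengths between $2n$ and $2n+N$. By Lemma \ref{mix} iii) and (\ref{rev}),
\[
\E\min\big(1,w(\pi\chi\bar\pi')\big)\geq\frac{c^3}{\rho_+}\int_0^\infty\P(w(\pi)>x)\,\P(w(\pi')>x)\,dx .
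\]
Put $N_n(x)=\sum_{|\pi|=n}\P(w(\pi)>x)$, with the sum taken modulo $\Gamma$. Summing over pairs and using (\ref{firstmom}), we find that $\int_0^\infty N_n^2\,dx$ is bounded uniformly in $n$. Also $N_n(x)\leq2q^{n+1}\min(1,\rho_+/x)$. Hence
\[
\sum_{|\pi|=n}\E\sqrt{w(\pi)}=\int_0^\infty\frac{N_n(x)}{2\sqrt x}\,dx=O(\sqrt n),
\]
where we used the Cauchy--Schwarz inequality on $[q^{-2n},q^{2n}]$ and the pointwise bound outside.

A long general path consists of a core path and two end pieces of bounded length. By Lemma \ref{mix} i) and $\E\sqrt w\leq\sqrt{\rho_+}$, the end pieces cost only a constant factor. Thus $\Lambda\leq1$.

\subsection{$\Lambda\leq1$ Implies Summability}

Fix a core edge $e$. For $\beta\in[1/2,1)$ and core edges $b$, let
\[
X_b=\sum_{\pi\ {\rm from}\ b}\beta^{|\pi|}\sqrt{w(\pi)},\qquad a=\max_b\E X_b<\infty .
\]
A connector to the maximizing orbit gives $\E[X_b|g_b]\geq c'a$, with $c'=2^{-N}c^{3/2}$.

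Let $\cF_n$ be generated by the $g_b$ of the first $n$ generations of descendants of $e$. For a path $\pi$ of length $n$ from $e$ to $b$, the weight $w(\pi)$ is $\cF_n$-measurable, and $\cB_b$ depends on $\cF_n$ only through $g_b$. Hence
\[
\E[X_e|\cF_n]\geq c'a\,\beta^n\sqrt{w(\pi)} .
\]
Doob's inequality yields $\P(\sup_\pi\beta^{|\pi|}\sqrt{w(\pi)}>K)\leq1/(c'K)$. Letting $\beta\uparrow1$, we see that $\sup_\pi w(\pi)<\infty$ almost surely, the supremum being over paths from $e$.

By Lemma \ref{mix} ii) and iii), for every $K$ there is $c_K>0$ such that, given $g_b$, some path from $b$ has weight at least $K$ with probability at least $c_K$. Consider the event that infinitely many paths from $e$ have weight at least $\delta$. On it,
\[
\limsup_n\P\big(\sup_\pi w(\pi)\geq K\delta\,\big|\,\cF_n\big)\geq c_K .
\]
By L\'evy's zero-one law, $\sup_\pi w(\pi)\geq K\delta$ almost surely on this event, for every $K$. So the event is null, and $w(\pi)\to0$ almost surely as $|\pi|\to\infty$.

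Apply this to $e$ and $\bar e$, and use (\ref{QP}). Then $\Q_e$-almost everywhere, $d\Q_b/d\Q_e$ tends to zero at infinity along the core. Its maximum over core edges is thus attained on a finite nonempty set $\cX$, which does not depend on $e$ and is equivariant. For a core edge $b$ and any edge $b'$,
\[
\int\frac{\one_{b\in\cX}}{|\cX|}\sum_{\gamma\in\Gamma}\frac{d\Q_{\gamma b'}}{d\Q_b}\,d\Q_b=\int\sum_{\gamma\in\Gamma}\frac{\one_{\gamma^{-1}b\in\cX}}{|\cX|}\,d\Q_{b'}\leq\rho_+ .
\]
So (\ref{summ}) holds on each event $\{b\in\cX\}$, and these events cover almost every configuration.

\medskip
\noindent{\bf Proof of Theorem \ref{crit}:} The first statement has just been proved. For almost every $\theta\notin\Sigma_T$ we have $n(\theta)=\|\Q_e^\theta\|$, by (\ref{disint}). If this is positive, the physical solution is resonant. It is summable by the proof of Theorem \ref{nosc}, so it has $\Lambda\leq1$.

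Conversely, a resonant solution with $\Lambda\leq1$ is summable. By Lemma \ref{mix} i), $Z_e$ and $Z_{\bar e}$ are $\P$-almost surely finite for core $e$. Then $\theta\notin\Sigma_T$ by Lemma \ref{link} i). \ep

\section{Spectral Diagrams}\label{secdiag}

On a pure point cluster, let $\Pi_\theta$ denote the eigenprojections and define the eigenfunction correlator
\[
\cE(e,b)=\sum_\theta|\bra\delta_b|\Pi_\theta\delta_e\ket|\ \geq\ \sup_{k\in{\mathbb Z}}|\bra\delta_b|U^k\delta_e\ket| .
\]
At an atom $\theta$ of $\mu_e$, the vector (\ref{uz}) tends to $\Pi_\theta\delta_e/\mu_e(\{\theta\})$. So $\cE(e,b)=\int|u(b)|\,\mu_e(d\theta)$. By (\ref{disint}), for a path $\pi$ from $e$ to $b$,
\be\label{corr}
\E\,\cE(e,b)=\int_\T d\theta\int\sqrt{w(\pi)}\,d\Q_e^\theta .
\ee
The value is unchanged if $e$ or $b$ is reversed.

\subsection{Uniform Phases}

\begin{thm}\label{haar}
Let the phases be uniformly distributed, and let $q\geq3$ and $C\in U(q)$ be arbitrary. For each cluster $T$ the following holds almost surely.\\
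i) If $\lambda_T>1$, or if $T$ is linear and $\lambda_T=1$, then every $\mu_e$ with $e$ in $T$ is equivalent to Lebesgue measure on $\T$.\\
ii) In all other cases $U_\omega(C)$ is pure point on $T$.\\
In case ii), for every path $(e_0,\dots,e_n)$,
\be\label{exact}
\E\,\cE(e_0,e_n)=\prod_{k=0}^{n-1}M_{e_ke_{k+1}} .
\ee
In particular, an irreducible coin gives pure point spectrum if $\lambda(C)\leq1$, and purely absolutely continuous spectrum equal to $\U$ if $\lambda(C)>1$.
\end{thm}
\pf Here $\rho=1$, so $n=1$ and the only reflecting solution is $p_e=1$. It is resonant, and $\Q_e=\P$ on $\cB_e$. Given the $\cB_b$ of the children $b$ of $e_0$, the $g_b$ are independent and uniform, while $w(e_1,\dots,e_n)$ is fixed. By induction,
\[
\E\sqrt{w(\pi)}=\prod_kM_{e_ke_{k+1}},
\]
so $\Lambda=\lambda_T$ for every $\theta$. Now apply Theorem \ref{nosc}, Proposition \ref{line}, Theorem \ref{crit} and (\ref{corr}). \ep

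\begin{rem}{\rm
By (\ref{exact}), for $\lambda(C)\leq 1$ and $C$ irreducible, the sum of the averaged correlator over the sphere of radius $n$ has exponential rate exactly $\lambda(C)$. Dynamical localization, with exponential decay after summation over spheres, therefore holds in the whole region $\lambda(C)<1$. Among irreducible coins the pure point phase is closed and the absolutely continuous phase is open. Mixed spectrum, examples of which appear in \cite{HJ}, can occur for uniform phases only if the coin is reducible.}
\end{rem}

\subsection{General Phases}

Let $M^-_{eb}$ and $M^+_{eb}$ be the infimum and the supremum of $\int|t_e(b)|\,h\,dg$ over all probability densities $h$ on $\U^{q-1}$ with $\rho_-^{q-1}\leq h\leq\rho_+^{q-1}$. These matrices are continuous in $C$, and entrywise
\[
\rho_-^{q-1}M\leq M^-\leq M\leq M^+\leq\rho_+^{q-1}M .
\]
Let $\lambda_T^\pm$ be the spectral radii of their blocks belonging to $T$.

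\begin{cor}\label{general}
Let $l\in L^2(\T)$. If $\lambda_T^+<1$, in particular if $\rho_+^{q-1}\lambda_T<1$, then $U_\omega(C)$ is almost surely pure point on $T$, and $\E\,\cE(e_0,e_n)\leq\rho_+\prod_kM^+_{e_ke_{k+1}}$. If $\lambda_T^->1$, in particular if $\rho_-^{q-1}\lambda_T>1$, it is almost surely purely absolutely continuous on $T$.
\end{cor}
\pf The conditioning used for Theorem \ref{haar} shows that $\E\sqrt{w(\pi)}$ lies between the products of the entries of $M^-$ and of $M^+$ along $\pi$. Hence $\lambda_T^-\leq\Lambda\leq\lambda_T^+$ for every reflecting solution.

If $\lambda_T^+<1$, then $\Sigma_T$ is empty by Lemma \ref{link} i), and the bound follows from (\ref{corr}) and (\ref{QP}). If $\lambda_T^->1$, then $T$ is branching, and Theorem \ref{crit} gives $n=0$ almost everywhere outside $\Sigma_T$. \ep

\begin{rem}{\rm
At the fully localizing coins of \cite{HJ} all clusters are finite, so $M^+$ is nilpotent. At the coins around which delocalization is proved there, the blocks of $S^y$ are cyclic permutations of length at least three, up to phases. Then $|t_e(b)|=1$ within each block, and $\lambda_T^-\geq2$. By continuity, Corollary \ref{general} recovers localization near the former coins, and delocalization for irreducible coins near the latter. The delocalization result of \cite{HJ} holds for every $\omega$, whereas ours holds almost surely.}
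\end{rem}

\subsection{An Explicit Transition for $q$ Even}

Take uniform phases, $q\geq 4$ even, and the irreducible coins $C(\kappa)$, $\kappa\in\R$, with scattering matrix
\[
S_{jk}=\frac2{q+i\kappa}-\delta_{jk}.
\]
As $\kappa\to\infty$ they tend to a fully localizing coin. With $X_b=\tan(\frac12\arg g_b)$, solving (\ref{deft}) gives
\[
|t_e(b)|^2=\frac{1+X_b^2}{1+(\kappa-\sum_{b'}X_{b'})^2} .
\]
The $X_b$ are independent standard Cauchy variables. Therefore
\[
\lambda(C(\kappa))=\frac{q-1}{\pi}\,(\varphi*\varphi*P_{q-2})(\kappa),
\]
where $\varphi(x)=(1+x^2)^{-1/2}$, $P_{q-2}$ is the Cauchy density of width $q-2$, and the convolutions are taken on $\R$.

A convolution of even functions strictly decreasing in $|x|$ has the same property, and this one vanishes at infinity. At $\kappa=0$ the triangle inequality in $\R^2$ gives $\sum_b|t_e(b)|>1$, so $\lambda(C(0))>1$. There is thus a unique $\kappa_c>0$ with $\lambda(C(\kappa_c))=1$. Almost surely, the spectrum is purely absolutely continuous for $|\kappa|<\kappa_c$ and pure point for $|\kappa|\geq\kappa_c$.

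\appendix
\section{Proof of Lemma \ref{mix}}\label{appA}

Fix a core edge $e$. For every $\eps>0$ there is a core path $\pi$ from $e$ with
\be\label{small}
\Q_e(w(\pi)>\eps)<\eps .
\ee
If the solution is summable, take a long initial segment of any core ray. If $\Lambda\leq1$, note that by (G) the number of core paths of length $n$ grows exponentially. The smallest value of $\E\sqrt{w(\pi)}$ among them therefore tends to zero, and (\ref{QP}) gives (\ref{small}). Since $w(\bar\pi)=1/w(\pi)$ almost everywhere and $\Q_e\neq0$, statement ii) follows, using (\ref{QP}) at the first edge of $\bar\pi$.

To prove i), observe that for any path $\pi'$ from $b'$ to $b''$, (\ref{mob}) gives
\[
p_{b'}(\zeta)=\E\int_\U\rho\big(2\theta+\arg(\zeta/\Phi_{\pi'}(\zeta'))\big)\,p_{b''}(\zeta')\,d\zeta' .
\]
Hence $p_{b'}>0$ everywhere as soon as, with positive probability, the image of $\{p_{b''}=0\}$ under $\Phi_{\pi'}$ has smaller measure than $\{\rho>0\}$. In particular, positivity passes from an edge to its ancestors. By (G) and continuity, it suffices to find one core edge with an everywhere positive density.

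Let $O=\{p_{\bar e}=0\}$, a closed set which we may assume nonempty. By (\ref{QP}), $g_{\bar e}=1/f_e\notin O$ holds $\Q_e$-almost everywhere. Choose $\eta>0$ such that $\Q_e({\rm dist}(g_{\bar e},O)>\eta)>\eta$. Take $\eps<\eta/4$ and $\pi$ as in (\ref{small}), and put $\Phi=\Phi_{\bar\pi}$. On a set of positive $\Q_e$-measure, both ${\rm dist}(g_{\bar e},O)>\eta$ and $|\Phi'(g_{\bar e})|\geq1/\eps$.

With $\zeta_0=\Phi^{-1}(0)$, we have on $\U$
\[
|\Phi'(\zeta)|=\frac{1-|\zeta_0|^2}{|\zeta-\zeta_0|^2}\leq\frac2{|\zeta-\zeta_0|}.
\]
On the set above we thus have $|g_{\bar e}-\zeta_0|\leq2\eps$ and $1-|\zeta_0|^2\leq4\eps$, so that $|\Phi'|\leq16\eps/\eta^2$ on $O$. Since $\Phi$ is $\cB_e$-measurable, $\Phi(O)$ has measure at most $16\eps/\eta^2$ with positive $\P$-probability. For small $\eps$, the density of the first edge of $\bar\pi$ is therefore positive everywhere.

So $p_*=\min p_e>0$, the minimum being over $\U$ and over core edges. The other assertions of i) follow from (\ref{QP}) and from the bound $\rho_+$ on the density of $g_e$ given $\cB_e$.

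For iii), use (G) to choose $\chi$ from $e$ to $b\in\Gamma e'$ so that some core edge $b'$ branches off $\chi$. Condition on $\cB_b$. Consider $g_b$, the $g$'s of the edges branching off $\chi$, and the phases of the interior edges of $\chi$. These variables are independent, with densities at most $\rho_+$. The weight $w(\chi)$ is a fixed, almost everywhere positive function of them. Also $f_e=\Phi(g_{b'})$, where the automorphism $\Phi$ is a fixed, almost everywhere defined function of the variables other than $g_{b'}$.

There is thus a deterministic $K$ such that $\max_\U|\Phi'|\leq K$ with conditional probability at least $1/2$. Then $f_e$, and hence $g_e$, has conditional density at least $p_*/2K$. Likewise, for small $c$, the event $w(\chi)<c$ has conditional probability at most $p_*/(4K\rho_+)$. As $\phi_e$ is independent of this event, it contributes at most $p_*/4K$ to the conditional density of $g_e$. Multiplying by $H$, averaging, and dividing by $p_e\leq\rho_+$, we obtain
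\[
\E\big[\one_{w(\chi)\geq c}\,H\,\big|\,g_e\big]\geq\frac{p_*}{4K\rho_+}\,\E H .
\]
There are finitely many pairs of orbits, so $c$ and $N$ can be chosen uniformly. \ep

\section{The Anderson Model}\label{appB}

\begin{thm}
Let $H=A+V$ on $l^2(\cT_q)$, $q\geq3$, where $A$ is the adjacency operator and the $V_x$ are i.i.d.\ with an absolutely continuous law. Then $H$ has almost surely no singular continuous spectrum.
\end{thm}
\pf Let $\varrho$ be the density of $V_x$. For $e=(x,y)$, let $R_e(z)$ be the diagonal element at $y$ of the resolvent of $H$ restricted to the branch of $e$. For ${\rm Im}\,z>0$,
\[
R_e=\Big(V_y-z-\sum_{b\ {\rm child\ of}\ e}R_b\Big)^{-1},\qquad G(x,x)=\Big(V_x-z-\sum_{e\ {\rm leaving}\ x}R_e\Big)^{-1},
\]
where $G$ is the Green function of $H$. For almost every $E$, the limits $R_e(E+i0)$ are almost surely finite and nonzero. The probability $p(E)$ that $R_e(E+i0)$ is real satisfies $p=p^{q-1}$, so it is $0$ or $1$.

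If $p(E)=1$, define $\Q_x^E$ by replacing $V_x$ with $V_x^*=E+\sum_{e\ {\rm leaving}\ x}R_e(E+i0)$ and weighting by $\varrho(V_x^*)$. The spectral measure $\mu_x$ of $\delta_x$ satisfies $\int\mu_x(dE)\,dV_x=dE$ \cite{SW}. The proof of Lemma \ref{link} ii) then gives
\[
\P(dV)\,\mu_x^s(dE)=\one_{p(E)=1}\,\Q_x^E(dV)\,dE .
\]
In particular $\Q_x^E$ is finite for almost every $E$.

Let $e=(x,y)$, and fix all potentials except $V_x$ and $V_y$. Both $\Q_x$ and $\Q_y$ live on a hyperbola $(V_x-a)(V_y-a')=1$, on which $R_e=1/(V_y-a')$. There they equal $\varrho(V_x)\varrho(V_y)\,dV_y$ and $\varrho(V_x)\varrho(V_y)\,dV_x$ respectively. Hence $\Q_y=R_e^2\,\Q_x$.

Proposition \ref{BK} now applies with $T=\cT_q$, with $\cB_e$ generated by the potentials in the branch of $e$, and with
\[
\Q_e=\Q_x,\qquad Y_e^k={\rm Im}\,R_e(E+i/k),\qquad v_e^k(b)=|R_e(E+i/k)|^2 .
\]
For $\Q_x$-almost every $V$, the pointwise limit $u$ of $G(\cdot,x)/G(x,x)$ solves $Hu=Eu$. It satisfies $|u(y)|^2=d\Q_y/d\Q_x$ for all $y$, so $u\in l^2$. It lies in the domain of $H$, since $Vu=Eu-Au$. Thus $\mu_x^s$ is almost surely carried by the eigenvalues of $H$. \ep

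\begin{thebibliography}{BLPS}
\bibitem[AAT]{AAT} R. Abou-Chacra, P. W. Anderson, D. J. Thouless, A selfconsistent theory of localization, {\it J. Phys. C} {\bf 6}, 1734--1752 (1973).
\bibitem[AL]{AL} A. Aggarwal, P. Lopatto, Mobility edge for the Anderson model on the Bethe lattice, arXiv:2503.08949 (2025).
\bibitem[ASW]{ASW} M. Aizenman, R. Sims, S. Warzel, Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs, {\it Probab. Theory Relat. Fields} {\bf 136}, 363--394 (2006).
\bibitem[AW]{AW} M. Aizenman, S. Warzel, Resonant delocalization for random Schr\"odinger operators on tree graphs, {\it J. Eur. Math. Soc.} {\bf 15}, 1167--1222 (2013).
\bibitem[BLPS]{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, Group-invariant percolation on graphs, {\it Geom. Funct. Anal.} {\bf 9}, 29--66 (1999).
\bibitem[BK]{BK} R. M. Burton, M. Keane, Density and uniqueness in percolation, {\it Commun. Math. Phys.} {\bf 121}, 501--505 (1989).
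\bibitem[CS]{CS} J. T. Chalker, S. Siak, Anderson localisation on a Cayley tree: a new model with a simple solution, {\it J. Phys.: Condens. Matter} {\bf 2}, 2671--2686 (1990).
\bibitem[DL]{DL} R. Durrett, T. M. Liggett, Fixed points of the smoothing transformation, {\it Z. Wahrsch. Verw. Gebiete} {\bf 64}, 275--301 (1983).
\bibitem[HJ]{HJ} E. Hamza, A. Joye, Spectral transition for random quantum walks on trees, {\it Commun. Math. Phys.} {\bf 326}, 415--439 (2014); arXiv:1212.6078.
\bibitem[JM]{JM} A. Joye, L. Marin, Spectral properties of quantum walks on rooted binary trees, arXiv:1307.2772 (2013).
\bibitem[JSW]{JSW} A. Joye, A. Schaefer, S. Warzel, Dynamical localization for general scattering quantum walks, arXiv:2602.12760 (2026).
\bibitem[Kl]{Kl} A. Klein, Extended states in the Anderson model on the Bethe lattice, {\it Adv. Math.} {\bf 133}, 163--184 (1998).
\bibitem[KoS]{KoS} M. Kotani, T. Sunada, Zeta functions of finite graphs, {\it J. Math. Sci. Univ. Tokyo} {\bf 7}, 7--25 (2000).
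\bibitem[KuS]{KuS} H. Kunz, B. Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, {\it Commun. Math. Phys.} {\bf 78}, 201--246 (1980).
\bibitem[LP]{LP} R. Lyons, R. Pemantle, Random walk in a random environment and first-passage percolation on trees, {\it Ann. Probab.} {\bf 20}, 125--136 (1992).
\bibitem[Si]{Si} B. Simon, {\it Orthogonal Polynomials on the Unit Circle, Part 1}, American Mathematical Society (2005).
\bibitem[SW]{SW} B. Simon, T. Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, {\it Comm. Pure Appl. Math.} {\bf 39}, 75--90 (1986).
\bibitem[T]{T} R. Tiedra de Aldecoa, Spectral and scattering properties of quantum walks on homogenous trees of odd degree, arXiv:2009.05336 (2020).
\bibitem[TT]{TT} A. Tserunyan, R. Tucker-Drob, The Radon--Nikodym topography of acyclic measured graphs, arXiv:2512.24741.
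\end{thebibliography}
\end{document}
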